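\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcounter{st}[section]
\renewcommand{\thest}{\thesection.\arabic{st}}
\newenvironment{stm}[1]{\par\medskip\refstepcounter{st}\noindent{\bf(\thest) #1.}\ \em}{\par\medskip}
\newenvironment{rmk}[1]{\par\medskip\refstepcounter{st}\noindent{\bf(\thest) #1.}\ }{\par\medskip}
\newenvironment{mainthm}[1]{\par\medskip\noindent{\bf Theorem #1.}\ \em}{\par\medskip}
\newcommand{\re}[1]{{\rm\bf(\ref{#1})}}
\newcommand{\pf}{\noindent{\em Proof}}
\newcommand{\fp}{\quad$\Box$\par\medskip}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
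\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\Hr}{H_{\rm red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Homogeneous spaces compactified}\\[7pt]
{\LARGE\bf by bundle chains}

\bigskip

\begin{quote}\small
{\bf Abstract.} Martens and Thaddeus compactified a split reductive group $G$ by stacks of $G$-bundles on chains of lines, framed at both ends. We extend their theorem to every homogeneous space $G/H$, over a perfect field of any characteristic. One framing is replaced by a reduction to $H$, which may degenerate in one parameter, and stability is prescribed by a polytope. The moduli stack is smooth and proper, with normal crossings boundary and projective coarse space. The degeneration can be omitted exactly when a cocharacter of $H$ contracts its unipotent radical. In characteristic zero we also determine which toroidal embeddings of a spherical space arise without degeneration. For symmetric spaces, all the simplicial ones do, including the wonderful compactification.
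\end{quote}

\bigskip

\noindent
Fix a split reductive group $G$ over a field $k$. Martens and Thaddeus \cite{mt} discovered that a single moduli problem accounts for all of its simplicial toroidal compactifications. The objects, called {\it bundle chains}, are $\Gm$-equivariant $G$-bundles on chains of projective lines, framed at the two endpoints. Their main theorem attaches to each simplicial stacky fan covering a Weyl chamber a smooth proper stack of such objects, in which $G$ is dense. Martens \cite{martens} subsequently treated non-simplicial fans, using good moduli spaces.

The group is only one of the homogeneous spaces $G/H$, however. De Concini and Procesi \cite{dp} constructed their wonderful compactification for all adjoint symmetric spaces, and its oldest instance, the space of complete quadrics, does not compactify a group. In characteristic zero, resolution of singularities gives every $G/H$ a smooth equivariant compactification, but says nothing about what the new points parametrize. The aim of this paper is to extend the theorem of Martens--Thaddeus to all subgroups $H$, in all characteristics.

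One would like simply to divide by $H$, and for complex reductive $H$ there are precedents. Kannan \cite{kannan} obtained the wonderful compactification of a symmetric space as a geometric invariant theory quotient of that of the group. Paradan \cite{paradan} compactified a Hamiltonian space by reducing its product with a group compactification. Martens and Thaddeus \cite{mtcut} related this to the non-abelian cuts of Woodward and Meinrenken \cite{woodward,meinrenken}, and identified their stacks as the universal cuts. Our \S2 is an algebraic form of this cutting procedure, free of characteristic and applicable to spaces that are not affine.

For general $H$, dividing is not enough. If $H$ is a maximal unipotent subgroup of $SL_2$, then $G/H$ is the punctured plane. Bundle chains supply the line at infinity, but nothing to fill the puncture. We will identify this obstruction exactly, and show that one further boundary divisor always removes it.

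\medskip

\noindent{\it The moduli problem.} We keep the framing at the endpoint $p_+$, and at the other endpoint $p_-$ ask only for a reduction to $H$. This gives a stack $\MM_{G/H}$ containing $G/H$. Call $H$ {\it graded\/} if some cocharacter of $H$ contracts its unipotent radical, as in non-reductive invariant theory \cite{bdhk}. Reductive and parabolic subgroups are graded. When $H$ is not graded, we choose a suitable cocharacter $\la$ of $G$ and allow a {\it degenerating reduction}: a reduction to $H_t=t^\la Ht^{-\la}$, where $t$ is a section of a line bundle and $H_0$ is the flat limit. For graded $H$, the term will just mean a reduction.

Stability depends on a Weyl-invariant polytope $\Pi$. The splitting type of the bundle must span the normal cone of a face of $\Pi$, and, however the bundle is split, the weight polytope of the reduction must meet that face. See \re{stab} and \re{target} for the precise definitions.

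\begin{mainthm}{A}
Let $k$ be perfect, and let $H\subset G$ be any closed subgroup scheme. For suitable $\Pi$, the $\Pi$-stable bundle chains with a framing at $p_+$ and a degenerating reduction to $H$ at $p_-$ form a smooth proper Artin stack, with finite inertia and projective coarse moduli space. It contains $G/H$ as a dense open $G$-orbit, whose complement is a divisor with simple normal crossings.
\end{mainthm}

In characteristic zero this stack is an orbifold. For $H=1$ it is a stack of Martens--Thaddeus. If $G/H$ is affine, $k$ need not be perfect. The next result shows that the degeneration is used only when it has to be.

\begin{mainthm}{B}
With the same hypotheses, $\MM_{G/H}$ has a proper $G$-invariant open substack containing $G/H$ if and only if $H$ is graded.
\end{mainthm}

Two further features of the group case do not survive in general. The stacks of Martens--Thaddeus are tame, and in positive characteristic this can be impossible, by \re{wild}. They are also toroidal with arbitrary simplicial fan, and here we find the exact range in characteristic zero.

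\begin{mainthm}{C}
Let $k$ be algebraically closed of characteristic zero, and let $G/H$ be spherical. A toroidal embedding of $G/H$ is the coarse moduli space of a separated open substack of $\MM_{G/H}$ if and only if its fan is simplicial and lies in the image of the positive Weyl chamber. If $G/H$ is symmetric, every simplicial toroidal embedding arises in this way.
\end{mainthm}

\noindent{\it Summary of the paper.} In \S1 we recall what is needed from \cite{mt} and let bundle chains take values, at $p_-$, in a smooth $G$-space. In \S2 we prove that the stable ones form a proper stack whenever this space is polarized in a suitable sense. In \S3 we construct a polarized space from any $G/H$, which gives Theorem A. Theorems B and C occupy \S4 and \S5, and \S6 returns to the group case.

\medskip

\noindent{\it Notation.} Let $T\subset B\subset G$ be a split maximal torus and a Borel subgroup, $W$ the Weyl group, $\Xi$ and $\La$ the character and cocharacter lattices, and $\La_\Q^+$ the positive Weyl chamber. We fix a $W$-invariant rational inner product on $\La_\Q$, identifying it with $\Xi_\Q$. A cocharacter $\la$ is written $t\mapsto t^\la$. The parabolic subgroup on which $\lim_{t\to0}t^\la gt^{-\la}$ exists is $P(\la)=L(\la)\ltimes U(\la)$. The space $\PP(V)$ consists of lines in $V$. Points are geometric points unless otherwise stated. The field is arbitrary in \S\S1--2 and perfect afterwards.

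\section{Bundle chains with a target}

\begin{rmk}{Definition}
A {\it chain\/} is a flat proper family of strings of projective lines, with endpoints $p_\pm$. It has a canonical $\Gm$-action. A {\it bundle chain\/} is an equivariant principal $G$-bundle $E$ on a chain, with $\Gm$ acting trivially over $p_\pm$. Over an algebraically closed field, $E$ reduces to $T$. It is then determined by its {\it splitting type}, the sequence in $\La$ of its weights at the nodes, which is unique up to $W$ \cite[2.11]{mt}.

Let $\MM_G$ be the stack of bundle chains framed at both endpoints, rigidified by $\Gm$, and having finite automorphism group. The last condition means that the weights are linearly independent and lie in one Weyl chamber \cite[2.13]{mt}. Changes of framing give an action of $G\times G$, which we write as left and right multiplication.
\end{rmk}

A {\it stacky fan\/} $\Si$ will be a simplicial fan in $\La_\Q^+$ together with an ordered list $\be_1,\dots,\be_N$ of nonzero lattice points, one on each ray. We identify a cone $\si$ with the set of indices of its rays. A bundle chain has {\it type} $\si$ if its splitting type is $(\be_i)_{i\in\si}$, in order. Let $\MM_G(\Si)\subset\MM_G$ consist of the chains whose type is a cone of $\Si$. Write $P_\si=L_\si\ltimes U_\si$ for $P(\sum_{i\in\si}\be_i)$, write $U_\si^-$ for the opposite unipotent group, and write $T_\si$ for the torus generated by the $\be_i$ with $i\in\si$.

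\begin{stm}{Theorem (Martens--Thaddeus)}\label{mt}
{\rm(a)} The stack $\MM_G$ is smooth, with separated diagonal and finite inertia. The substack $\MM_G(\Si)$ is open, invariant, separated and of finite type, and contains $G$ as a dense open substack. It is proper if $\Si$ covers $\La_\Q^+$.

{\rm(b)} It is covered by smooth equivariant morphisms $\A^\si\times G\times G\to\MM_G(\Si)$, for $\si\in\Si$. Where all $x_i\ne0$ these are given by $(x,g,h)\mapsto gx^\be h$, with $x^\be=\prod x_i^{\be_i}$, and we use this notation for all $x$. Let $e_\si$ be the image of $(0,1,1)$. Then the points of type $\si$ are the $ge_\si h$, and $x^\be\in Te_\tau$ for $\tau=\{i\mid x_i=0\}$.

{\rm(c)} One has $ge_\si h^{-1}\cong e_\si$ if and only if $g=u'lz$ and $h=ul$ for some $u'\in U_\si^-$, $u\in U_\si$, $l\in L_\si$ and $z\in T_\si$.

{\rm(d)} The stack $\MM_T(\Si)$ is the toric stack $[(\A^0_\Si\times T)/\Gm^N]$, where $\A^0_\Si\subset\A^N$ consists of the points whose vanishing coordinates form a cone of $\Si$.
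\end{stm}

For (a) see \cite[3.1, 3.4, 4.2]{mt}, and for (b) and (d) see \cite[2.7, 4.3]{mt} and the proof of \cite[4.2]{mt}. Part (c) is \cite[2.19]{mt}, the factor $z$ being contributed by automorphisms of the chain \cite[2.7]{mt}.

\begin{rmk}{Definition}
A {\it target\/} is a stack $\Y=[\tilde Y/\Gm]$, where $\tilde Y$ is a smooth $G\times\Gm$-variety. Any smooth $G$-variety is an example. A {\it $\Y$-valued bundle chain\/} is a bundle chain $E$ with a framing at $p_+$ and a $G$-equivariant morphism $p_-^*E\to\Y$. For $\Y=G/H$, the latter is a reduction of $p_-^*E$ to $H$.

Framing $E$ at $p_-$ turns this morphism into a point of $\Y$. Accordingly we put
$$\MM_\Y=[(\MM_G\times\Y)/G],\qquad \MM_\Y(\Si)=[(\MM_G(\Si)\times\Y)/G],$$
and write points as $[m,y]$, with $[mg,y]\cong[m,gy]$. The group $G$ still acts on the left, and the chains without nodes form a copy of $\Y$.
\end{rmk}

Every $\Y$-valued bundle chain with finite automorphism group belongs to $\MM_\Y$, since automorphisms preserving two framings preserve the morphism to $\Y$.

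\begin{stm}{Proposition}\label{snc}
The stack $\MM_\Y(\Si)$ is smooth and of finite type, with separated diagonal. The complement of $\Y$ is a divisor with simple normal crossings. It remains so if we add the locus where $y$ lies in a given smooth invariant divisor of $\Y$.
\end{stm}

\pf. The diagonal is separated because that of $\MM_G$ is. By \re{mt}(b), the morphisms $\A^\si\times G\times\tilde Y\to\MM_\Y(\Si)$ given by $(x,g,y)\mapsto[gx^\be,y]$ form a smooth atlas. The locus where the type contains $i$ pulls back to $x_i=0$ if $i\in\si$, and to the empty set otherwise. The additional locus is pulled back from the third factor. \fp

\section{The stability condition}

In contrast to the group case, $\MM_\Y(\Si)$ need not be separated: by \re{mt}(c), the stabilizer of $y$ in $U_\si T_\si$ gives automorphisms of $[e_\si,y]$. So the position of $y$ has to be restricted too.

Let $V$ be a finite-dimensional $G$-module. For $y\in\PP(V)$, let $\Delta(y)\subset\Xi_\Q$ be the convex hull of the weights of $T$ that occur in $y$. Put
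$$d(y)=\max_{g\in G}\,\dist(0,\Delta(gy)),\qquad \PP(V)_{\le r}=\{y\mid d(y)\le r\},$$
for $r\ge0$. This is the measure of instability of Hesselink and Kirwan \cite{hesselink,kirwan}. It takes finitely many values, as there are finitely many polytopes $\Delta(y)$. We need the following standard facts, in which stable points are understood to have finite stabilizer.

\begin{stm}{Lemma}\label{hm}
Let $P\supset T$ be any parabolic subgroup.

{\rm(a)} A point $y$ is semistable (resp.\ stable) if and only if $0$ lies in $\Delta(py)$ (resp.\ its interior) for all $p\in P$.

{\rm(b)} One has $d(y)=\max_{p\in P}\dist(0,\Delta(py))$.

{\rm(c)} The set $\PP(V)_{\le r}$ is open.
\end{stm}

\pf. For a cocharacter $\mu$ of $G$, let $m(y,\mu)$ be the least weight of $\mu$ occurring in $y$. It is unchanged when $\mu$ is conjugated by $P(\mu)$. Now $P\cap P(\mu)$ contains a maximal torus, necessarily of the form $p^{-1}Tp$ with $p\in P$. So there is $\mu'\in\La$, conjugate to $\mu$, with
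$$m(y,\mu)=m(py,\mu')=\min_{\chi\in\Delta(py)}\chi\cdot\mu'.$$
Part (a) is therefore the Hilbert--Mumford criterion. Likewise, each side of (b) is at most $r$ if and only if $m(y,\mu)\le r|\mu|$ for all $\mu$. Finally, the complement of $\PP(V)_{\le r}$ is a finite union of sets $G\cdot\{y\mid m(y,\mu)>r|\mu|\}$ with $\mu\in\La$. Each is closed, since the braces enclose a linear subspace preserved by $P(\mu)$. \fp

\begin{rmk}{Definition}
A {\it polarization\/} of a target $\Y$ consists of $V$ and $r$ as above and an equivariant morphism $\phi:\Y\to\PP(V)_{\le r}$ which is proper and quasi-finite.

Let $r'$ be the least value of $d$ on $\PP(V)$ exceeding $r$, or $\infty$ if there is none. A simple $W$-invariant polytope $\Pi\subset\Xi_\Q$ is {\it adapted\/} if

(i) no vertex lies on a wall of a Weyl chamber;

(ii) $\Pi$ contains the closed ball of radius $r$ in its interior, and lies in the open ball of radius $r'$;

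(iii) for every face $F$ of $\Pi$ and every nonempty set $S$ of weights of $V$, the affine spans of $F$ and $S$ are disjoint or transverse.
\end{rmk}

Suppose $\be$ attains its minimum on $\Pi$ at a strictly antidominant vertex $\chi$. Comparing $\chi$ with its simple reflections shows that $\be$ is dominant. So by (i), the inner normal cones at the antidominant vertices, with their faces, form a fan $\Si$ with support $\La_\Q^+$. It is simplicial since $\Pi$ is simple. Make it a stacky fan in any way. For $\si\in\Si$, let $F_\si$ be the face of $\Pi$ on which all $\be_i$ with $i\in\si$ are minimal. The zero cone corresponds to $\Pi$ itself.

\begin{stm}{Lemma}\label{exist}
Adapted polytopes exist.
\end{stm}

\pf. The convex hull of a suitable finite $W$-invariant set of points off the walls satisfies (i) and (ii). Describe it by inequalities $\chi\cdot w\be_i\ge-c_i$, where $w\in W$ and the $\be_i$ are the dominant facet normals. A small change in $c\in\Q^N$ preserves invariance. It also preserves (i) and (ii), as the new vertices are near old ones.

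Let $A$ be either $\Xi_\Q$ or the affine span of a set of weights, and let $I$ be a set of indices. Whenever $(\be_i)_{i\in I}:A\to\Q^I$ is not surjective, require that its image miss $(-c_i)_{i\in I}$. This excludes $c$ from finitely many proper affine subspaces. Every face is $W$-conjugate to one containing an antidominant vertex, and the facets containing such a face have the form $\chi\cdot\be_i=-c_i$. So the case $A=\Xi_\Q$ shows that the polytope is simple, and the other cases give (iii). \fp

\begin{rmk}{Definition}\label{stab}
Let $\Y$ be polarized and $\Pi$ adapted. A point $[ge_\si,y]$ of $\MM_\Y(\Si)$ is {\it $\Pi$-stable\/} if
$$\Delta(p\,\phi(y))\cap F_\si\ne\emptyset\quad\mbox{for all }p\in P_\si.$$
By \re{mt}(c), this says that the weight polytope of $\phi(y)$ meets $F_\si$ for every identification of the bundle with the split bundle of type $\si$. A family is $\Pi$-stable if its geometric fibers are.
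\end{rmk}

\begin{stm}{Theorem}\label{cut}
The $\Pi$-stable chains form a $G$-invariant open substack $\MM_\Y(\Pi)$ of $\MM_\Y(\Si)$ containing $\Y$. It is smooth and proper, with finite inertia and projective coarse moduli space.
\end{stm}

We first map $\MM_G(\Si)$ to a projective space. Choose an integer $a>0$ so that $a\Pi$ has integral vertices. Let $V_\Pi$ be the sum of the simple $G$-modules whose highest weights are the dominant vertices of $a\Pi$. Its weights have convex hull $a\Pi$, and each vertex has multiplicity one. Let $\pr_\si\in\End V_\Pi$ be the projection onto the weight spaces in $aF_\si$.

\begin{stm}{Lemma}\label{psi}
The representation $V_\Pi$ induces an equivariant, proper, quasi-finite morphism $\psi:\MM_G(\Si)\to\PP(\End V_\Pi)$ with $\psi(e_\si)=[\pr_\si]$.
\end{stm}

\pf. Let $-c_i$ be the minimum of $\be_i$ on $\Pi$. For $x\in\Gm^\si$, the operator $(\prod x_i^{ac_i})\,x^\be$ acts on the weight space of $\chi$ by $\prod x_i^{ac_i+\chi\cdot\be_i}$. The exponents are nonnegative integers, and all vanish exactly when $\chi\in aF_\si$. So this operator extends to $\A^\si$ without zeros, and its value at $0$ is $\pr_\si$. This defines $\psi$ on the atlas \re{mt}(b). It descends, and is equivariant, since $G$ is dense in the smooth stack and projective space is separated. It is proper by \re{mt}(a).

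As the inertia is finite, it remains to show that each fiber has finitely many points. The points not isolated in their fibers form a closed invariant set. If it is nonempty, then by \re{mt}(b) it contains $e_\si$ for some maximal cone $\si$. Then $\pr_\si$ has rank one, so every point in the same fiber has maximal type $\tau$. By \re{mt}(c), the point $ge_\tau h^{-1}$ is determined by $gB^-$ and $hB$, where $B^-$ is opposite to $B$. Since the vertex $aF_\tau$ is a regular lowest weight, these cosets are determined by the image and kernel of $g\pr_\tau h^{-1}$. So the fiber is finite, a contradiction. \fp

\pf\ of \re{cut}. Let $M$ be the image of $\psi$. Embed $M\times\PP(V)$ in $\PP(\End V_\Pi\otimes V^{\otimes a})$, and let $h\in G$ act by $(f,y)\mapsto(fh^{-1},hy)$. Every orbit contains a point $(g\pr_\si,y)$. If $p\in P_\si$ has Levi component $l$, then $\pr_\si p^{-1}=l^{-1}\pr_\si$. Hence the weight polytope of $p\cdot(g\pr_\si,y)$ is the set of differences
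$$a\,(\Delta(py)-F_\si).$$
By \re{hm}(a), the point is semistable if and only if every $\Delta(py)$ meets $F_\si$. Thus, if $Q\subset M\times\PP(V)$ is the semistable locus, $\MM_\Y(\Pi)$ is the inverse image of $[Q/G]$ under $\psi\times\phi$. In particular it is open, hence smooth, and it is clearly invariant. We make three observations about $Q$.

First, all of its points are stable. Otherwise $0$ lies in some $\Delta(py)-F_\si$, but not in its interior. Then for some $\mu\ne0$, the minimum of $\mu$ on $\Delta(py)$ equals its maximum on $F_\si$. The faces where these are attained meet and lie in a common hyperplane, contradicting (iii).

Second, $Q\subset M\times\PP(V)_{\le r}$. For if every $\Delta(py)$ meets $\Pi$, then $d(y)<r'$ by \re{hm}(b) and (ii), and so $d(y)\le r$.

Third, $Q$ contains $(1,y)$ whenever $d(y)\le r$, since every $\Delta(gy)$ then meets $\Pi$ by (ii). Hence $\Y\subset\MM_\Y(\Pi)$.

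By the first observation, $G$ acts properly on $Q$ with projective geometric quotient $Q/G$ \cite[1.10, 2.5, App.\ 1C]{git}, and $[Q/G]\to Q/G$ is proper and quasi-finite. By the second, together with \re{psi} and the definition of a polarization, $\MM_\Y(\Pi)\to[Q/G]$ is proper and quasi-finite. So $\MM_\Y(\Pi)$ is proper, with finite diagonal. Its coarse moduli space \cite{km} is finite over $Q/G$, hence projective. \fp

\section{Degenerating reductions}

From now on $k$ is perfect. Let $H\subset G$ be a closed subgroup scheme, and let $H_u$ be the unipotent radical of the smooth group $\Hr$.

\begin{rmk}{Definition}
The group $H$ is {\it graded\/} if some cocharacter of $H_{\bar k}$ has only positive weights on $\Lie H_u$. This is vacuous if $H_u=1$.
\end{rmk}

\begin{stm}{Lemma}\label{lambda}
There is a cocharacter $\la$ of $G$ with $\Hr\subset P(\la)$ and $H_u\subset U(\la)$. If $H$ is graded, $\la$ may be chosen with values in $H$. If not, then $\la^{-1}(\bar H)$ is finite, where $\bar H$ is the image of $\Hr$ in $L(\la)$.
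\end{stm}

\pf. Suppose $H$ is graded, and let $S\subset\Hr$ be a maximal torus over $k$. The cocharacters of $S_{\bar k}$ positive on $\Lie H_u$ are permuted by the normalizer of $S$ and by the Galois group. Summing over an orbit gives one, $\la$, fixed by both. It is orthogonal to the roots of $\Hr/H_u$, so its weights on $\Lie\Hr$ are nonnegative. Hence $P(\la)$ contains the identity component of $\Hr$, and $U(\la)$ contains $H_u$. The normalizer meets every component and centralizes $\la$, so $\Hr\subset P(\la)$.

Suppose $H$ is not graded. By the Borel--Tits theorem \cite[\S3]{bt}, some parabolic $k$-subgroup contains $\Hr$ and has $H_u$ in its unipotent radical. Write it as $P(\la)$. If $\la$ had values in $\bar H$, a positive multiple of it would lift to a cocharacter of $H_{\bar k}$. The lift would be conjugate under $U(\la)$ to that multiple, hence positive on $\Lie U(\la)\supset\Lie H_u$, a contradiction. \fp

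Fix such a $\la$, choose $T$ to contain it, and write $P=P(\la)$ and $L=L(\la)$. Let $\HH\subset G\times\A^1$ be the scheme-theoretic closure of the family $H_t=t^\la Ht^{-\la}$, $t\ne0$. It is a closed subgroup scheme, flat over $\A^1$. The quotient $\tilde Y=(G\times\A^1)/\HH$ is therefore a separated scheme \cite[4.C]{anan}. It is smooth over $\A^1$, since $G\times\A^1$ is faithfully flat over it. The group $G$ acts on it from the left, and $\Gm$ acts by
$$s\cdot(g,t)=(gs^{-\la},st).$$

\begin{rmk}{Definition}\label{target}
Let $\Y_H=G/H$ if $H$ is graded, and $\Y_H=[\tilde Y/\Gm]$ otherwise. A {\it degenerating reduction\/} of a $G$-bundle $E$ is an equivariant morphism $E\to\Y_H$.

In the second case this amounts to a line bundle on the base, a section $t$ of it, and, in each local trivialization of the line bundle, a reduction of $E$ to $H_t$. Rescaling $t$ by $s$ must translate the reduction by $s^{-\la}$. The map $(g,t)\mapsto gt^\la H$ identifies the locus $t\ne0$ in $\Y_H$ with $G/H$, and its complement is a smooth divisor. So $\Y_H$ is a stack-theoretic version of an elementary embedding in the sense of Luna--Vust \cite{lv}.
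\end{rmk}

\begin{rmk}{Example}
Let $H$ be a maximal unipotent subgroup of $SL_2$, and $\la$ the coroot. Then $\tilde Y=(\A^2\setminus0)\times\A^1$, with $s\cdot(v,t)=(s^{-1}v,st)$. So $\Y_H$ is the blow-up of the plane at the origin, and the divisor $t=0$ fills the puncture.
\end{rmk}

\begin{stm}{Theorem}\label{pol}
For every $H$, the target $\Y_H$ admits a polarization.
\end{stm}

\pf. We will (1) replace $\Y_H$ by a bundle of affine varieties over $G/P$, and (2) complete this bundle so that the points at infinity are more unstable than the others. In these two steps $H$ is assumed smooth; (3) removes the assumption.

Step (1). We claim that there are an affine $P$-variety $Z$ and a proper, quasi-finite, equivariant morphism $\Y_H\to G\times^PZ$, such that the limits $\lim_{s\to0}s^\la z$ exist for all $z\in Z$ and form a single $L$-orbit.

Whether or not $H$ is graded, let $\tilde Z=(P\times\A^1)/\HH$, so that $\tilde Y=G\times^P\tilde Z$. The projection $p\mapsto\bar p$ from $P$ to $L$ takes $\HH$ into $\bar H$, so it induces $\kappa:\tilde Z\to L/\bar H$. Also $\bar H\subset H_0$, since $\bar h=\lim t^\la ht^{-\la}$. So $l\mapsto(l,0)$ induces a section $\iota$ of $\kappa$, which is a closed immersion. Consider the second action of $\Gm$ on $\tilde Z$ given by
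$$s*(p,t)=(s^\la ps^{-\la},st).$$
It satisfies $\lim_{s\to0}s*z=\iota\kappa(z)$.

We show that $\tilde Z$ is affine, working over $\bar k$. By Sumihiro's theorem \cite{sumihiro}, this smooth variety is covered by $*$-invariant affine open sets $O$. The affine open sets $O'=\iota^{-1}(O)$ cover $L/\bar H$. A point whose limit is in $O$ is itself in $O$, so $\kappa^{-1}(O')=O\times_{L/\bar H}O'$, which is affine. Thus $\kappa$ is affine. And $L/\bar H$ is affine because the identity component of $\bar H$ is reductive \cite{richardson}.

If $H$ is graded, let $Z=P/H$, the fiber of $\tilde Z$ over $t=1$. As $\la$ has values in $H$, the limit of $s^\la pH$ is $\bar pH$, and the claim holds.

If $H$ is not graded, consider the first action of $\Gm$ on $\tilde Z$. It lies over translation by $s^{-\la}$ on $L/\bar H$, so by \re{lambda} its stabilizers are finite. All points of the affine variety $\tilde Z$ are therefore stable, and $[\tilde Z/\Gm]$ is proper and quasi-finite over $Z=\Spec k[\tilde Z]^{\Gm}$. On $Z$, left translation by $s^\la$ agrees with $*$, so the limits exist and form the image of $L/\bar H$. This proves the claim.

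Step (2). Embed $Z$ as a closed subvariety of a $P$-module $V_1$ which it spans. Since the limits exist, the weights of $\la$ on $V_1$ are nonnegative. Let $\bar Z$ be the closure of $Z$ in $\PP(k\oplus V_1)$.

Let $\theta\in\Xi$ be a positive multiple of $\la$. It extends to a character of $P$, and the dual of the line bundle $G\times^P\theta$ on $G/P$ is ample. So if the multiple is large, $\mathcal O(1)$ is very ample on $G\times^P\PP((k\oplus V_1)\otimes\theta)$. Let $V$ be dual to its space of sections. We obtain an equivariant closed immersion $G\times^P\bar Z\to\PP(V)$, given on $\bar Z$ by an injection of $P$-modules
$$(k\oplus V_1)\otimes\theta\longrightarrow V.$$
Let $r=|\theta|$. It suffices to show that a point $z\in\bar Z$ has $d(z)\le r$ exactly when $z\in Z$, for then $G\times^PZ$ is closed in $\PP(V)_{\le r}$.

If $z\in Z$ and $p\in P$, then $pz$ has a nonzero component in $k$, so $\theta\in\Delta(pz)$. By \re{hm}(b), $d(z)\le r$.

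Now let $z=[0,v]\in\bar Z\setminus Z$. Denote by a subscript $0$ the projection of $V_1$ onto its $\la$-invariant part. On $Z$ this projection is the limit map, so its image is one $L$-orbit. Hence a homogeneous $L$-invariant polynomial $f$ of degree $e>0$ on the invariant part takes a constant value $c$ on that image. All points $[\zeta,w]$ of $\bar Z$ then satisfy $f(w_0)=c\,\zeta^e$, and so $f(v_0)=0$. By the Hilbert--Mumford criterion there is $l\in L$ such that $0$ is not in the convex hull of the weights of $lv_0$. The remaining weights of $lv$ pair positively with $\la$. So every point of $\Delta(lz)$ has the form $\theta+\chi$ with $\chi\ne0$ and $(\theta,\chi)\ge0$. Then $|\theta+\chi|>|\theta|$, and hence $d(z)>r$.

Step (3). Let $H$ be non-smooth, and let $\phi':\Y_{\Hr}\to\PP(V)_{\le r}$ be a polarization. The morphism $\Y_{\Hr}\to\Y_H$ is induced by an equivariant morphism $f$ of smooth varieties. Locally in the flat topology, $f$ is a base change of $H/\Hr\to\Spec k$ or of $\HH/\HH_{\rm red}\to\A^1$. In both cases the source is a nilpotent thickening of the base, so $f$ is finite, faithfully flat and purely inseparable.

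Hence, for a large power $q$ of the characteristic, $q$th powers of functions descend along $f$. Let $V^{(q)}$ be the Frobenius twist of $V$. The morphism $\PP(V)\to\PP(V^{(q)})$ raising coordinates to the $q$th power is finite and equivariant, and multiplies $d$ by $q$. Its composite with $\phi'$ descends to an equivariant $\phi:\Y_H\to\PP(V^{(q)})_{\le qr}$. Since $f$ is finite and surjective, the affine diagonal of $\Y_H$ is finite along with that of $\Y_{\Hr}$, and $\phi$ is proper and quasi-finite along with $\phi'$. \fp

\pf\ of Theorem A. Polarize $\Y_H$ by \re{pol}, and choose an adapted $\Pi$ by \re{exist}. Then $\MM_{\Y_H}(\Pi)$ has the required properties by \re{cut}. The statement about the boundary is \re{snc}, applied with the divisor $t=0$ when $H$ is not graded. \fp

\begin{rmk}{Remark}
If $G/H$ is affine, Step (2) alone polarizes it, with $\la=0$ and $Z=G/H$. In this case Theorem A holds over any field, with ordinary reductions.
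\end{rmk}

\section{When the degeneration is needed}

Theorem B is part of the following statement. Its third condition shows that the obstruction has nothing to do with chains. If $H$ is not graded, the $H$-bundle $G\to G/H$ does not extend equivariantly to any equivariant compactification, even a stack.

\begin{stm}{Theorem}\label{nec}
The following are equivalent.

{\rm(a)} The group $H$ is graded.

{\rm(b)} There is a proper $G$-invariant open substack $\X\subset\MM_{G/H}$ containing $G/H$.

{\rm(c)} The morphism $BH\to BG$ factors through an algebraic stack $\QQ$, proper over $BG$, in such a way that $BH\to\QQ$ has a left inverse $\rho$.
\end{stm}

\pf. That (a) implies (b) was shown in \S3. Given (b), let $\QQ=[\X/G]$, the stack obtained by forgetting the framing at $p_+$. The reduction at $p_-$ defines $\rho$, giving (c).

Assume (c). We may suppose $k$ algebraically closed. Let $R=k[[t]]$ and $K=k((t))$. The plan is to find a large subset of $H_u(K)$ which can be conjugated into $G(R)$, and to deduce that it can be made integral by conjugating within $H$.

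Choose a closed immersion $\iota$ of $H_u$ into an $\Hr$-module $N$, equivariant for conjugation, with $\iota(1)=0$ and with image spanning $N$. Its derivative makes $\Lie H_u$ a submodule of $N$. Identify the variety $H_u$ with an affine space having origin $1$, and expand $\iota(su)=\sum_{j\ge1}s^j\iota_j(u)$ for scalars $s$. The vectors $\iota_j(u)$, for $u\in H_u(k)$, span $N$. By Vandermonde's determinant, $t^{-j}\iota_j(u)$ is a $k$-linear combination of vectors $\iota(ct^{-1}u)$ with $c\in k$. So there is a finite set $\Gamma\subset H_u(K)$ with
$$t^{-1}N_R\subset\sum_{\gamma\in\Gamma}R\,\iota(\gamma).$$
By \re{lambda}, $H_u\subset U(\la)$. So for $g=t^{n\la}$ with $n$ large, we have $g\Gamma g^{-1}\subset G(R)$.

The trivial $H$-bundle defines a $K$-point of $\QQ$. Use $g$ to identify its image in $BG$ with the generic fiber of the trivial $G$-bundle over $R$, so that $\gamma\in H(K)$ acts on the latter by $g\gamma g^{-1}$. By properness, the $K$-point extends to $\xi\in\QQ(R')$, lying over the trivial $G$-bundle, for some valuation ring $R'$ dominating $R$. We enlarge $R'$ freely, and take its fraction field $K'$ algebraically closed. The morphism $\Aut\xi\to G_{R'}$ is a base change of the diagonal of $\QQ\to BG$, so it is proper. Therefore each $\gamma\in\Gamma$ extends to an automorphism of $\xi$.

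Apply $\rho$, and trivialize the $H$-bundle $\rho(\xi)$ over $R'$. We obtain $h\in H(K')$ such that $h\Gamma h^{-1}$ lies in $H(R')\cap H_u(K')=H_u(R')$. Then $h\,\iota(\gamma)\in N_{R'}$ for all $\gamma\in\Gamma$, whence
$$hN_{R'}\subset tN_{R'}.$$
So all eigenvalues of $h$ on $N$, and in particular on $\Lie H_u$, have positive valuation. Let $S$ be a maximal torus of $\Hr$. The semisimple part of some positive power of $h$ is conjugate to an element of $S(K')$, at which every weight of $S$ on $\Lie H_u$ has positive valuation. Thus $0$ is not in the convex hull of these weights, and some cocharacter of $S$ is positive on all of them. \fp

\begin{rmk}{Remark}\label{wild}
Let $k$ have characteristic $p$, and let $H$ be a finite constant group of order divisible by $p$. Then no $\X$ as in (b) is tame. Indeed, an element $\gamma\in H$ of order $p$ is unipotent, so over $\bar k$ there is a cocharacter $\mu$ with $t^\mu\gamma t^{-\mu}\to1$. Taking $g=t^\mu$ in the proof above extends $\gamma$ to an automorphism of $\xi$ of order $p$. On the closed fiber its image in $G$ is trivial, so it is an automorphism of a point of $\X$. It is nontrivial there, because its image in $H$ is.
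\end{rmk}

\section{Spherical and symmetric spaces}

In this section $k$ is algebraically closed of characteristic zero, and $X=G/H$ is spherical, with open $B$-orbit $X^\circ$. Here stability takes a simpler form, and no polytope is needed.

Let $P_X=L_X\ltimes U_X$ be the stabilizer of $X^\circ$, with $T\subset L_X$. Consider the characters $\chi$ for which some nonzero rational function satisfies $f_\chi(by)=\chi(b)f_\chi(y)$ for $b\in B$. They form the character lattice of a quotient torus $A$ of $T$. Let $\pi$ be the induced map from $\La_\Q$ to the rational cocharacters of $A$; it kills the coroots of $L_X$. Sending $v$ to $\chi\mapsto v(f_\chi)$ identifies the $G$-invariant valuations with a cone $\mathcal V\supset\pi(\La_\Q^+)$.

We use the classification and local structure of toroidal embeddings \cite{lv,bp}, \cite[29.1]{timashev}. These embeddings $X(\Phi)$ correspond to fans $\Phi$ in $\mathcal V$. The rays of $\Phi$ are spanned by the valuations of the boundary divisors, and $X(\Phi)$ is complete exactly when $\Phi$ covers $\mathcal V$. Let $A(\Phi)$ be the toric variety of $\Phi$. Then $A$ can be identified with a $T$-orbit in $X^\circ$ so that $U_X\times A\to X^\circ$ is an isomorphism, extending to an open immersion
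$$U_X\times A(\Phi)\longrightarrow X(\Phi)$$
whose $G$-translates cover $X(\Phi)$.

\begin{rmk}{Definition}
Let $\Phi$ be a simplicial fan in $\pi(\La_\Q^+)$. Over each of its rays choose a dominant $\be_i\in\La$, central in $L_X$, with $\pi(\be_i)$ spanning the ray. This is possible because orthogonal projection along the coroots of $L_X$ preserves dominance. The cones spanned by the $\be_i$ according to the pattern of $\Phi$ form a stacky fan $\Si$, mapped bijectively onto $\Phi$ by $\pi$. Call it a {\it lift\/} of $\Phi$.

A point $[ge_\si,y]$ of $\MM_X(\Si)$ is {\it generic\/} if $y$ lies in the open $P_\si$-orbit $P_\si X^\circ$. In other words, the reduction at $p_-$ has an open orbit under the automorphisms of the unframed bundle.
\end{rmk}

\begin{stm}{Theorem}\label{sph}
{\rm(a)} If $\Si$ is a lift of $\Phi$, the generic chains form a $G$-invariant open substack $\NN\subset\MM_X(\Si)$. It is a smooth separated Deligne--Mumford stack with coarse moduli space $X(\Phi)$. It is covered by translates of $U_X\times\mathcal A$, where $\mathcal A$ is the toric orbifold of $\Phi$ with ray vectors $\pi(\be_i)$.

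{\rm(b)} Conversely, if $X(\Phi)$ is the coarse moduli space of a separated open substack of $\MM_X$ containing $X$, then $\Phi$ is simplicial and lies in $\pi(\La_\Q^+)$.
\end{stm}

\pf. (a): Step (1), the morphism to $X(\Phi)$. The choice of the $\be_i$ gives $P_\si\supset P_X$ and $U_\si\subset U_X$. In particular $P_\si X^\circ=P_\si A$. By \re{mt}(c), every generic chain then has the form $[ge_\si,a]$ with $a\in A$. So $\NN$ is the union of the images of the open sets $\A^\si\times G\times X^\circ$ in the atlas of \re{snc}, and it is open and invariant.

On these sets, writing points of $X^\circ$ as $ua$, consider
$$(x,g,ua)\longmapsto g\,(x^\be ux^{-\be})\,(x^\be a).$$
The first bracket extends to a morphism to $U_X$, as the $\be_i$ are dominant. The second extends to a morphism to $A(\Phi)$, as $\pi(\si)\in\Phi$. We get morphisms to the separated variety $X(\Phi)$ which induce the identity on the dense substack $X$. They descend to an equivariant $\rho:\NN\to X(\Phi)$.

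Step (2), a chart. An automorphism of $[e_\si,a]$ consists of an element $h\in G$ fixing $a$ and an isomorphism $e_\si h^{-1}\cong e_\si$. By \re{mt}(c), $h\in U_\si T_\si$. Since $X^\circ=U_X\times A$, it follows that $h$ lies in the kernel of $T_\si\to A$, which is finite. So $\NN$ has finite automorphism groups.

By \re{mt}(d), $\mathcal A=[(\MM_T(\Si)\times A)/T]$ is a stack of $A$-valued $T$-bundle chains. Extension of structure group gives
$$j:U_X\times\mathcal A\longrightarrow\NN,\qquad(u,[m,a])\longmapsto[um,a].$$
The composite $\rho j$ is the coarse moduli morphism onto $U_X\times A(\Phi)$, because the two agree on $U_X\times A$. Hence $j$ is injective on isomorphism classes. It is also injective on automorphisms, hence representable, and it is quasi-finite by the previous paragraph. It is separated, since its source is separated and $\NN$ has separated diagonal. Finally, it is an open immersion on the dense substack $U_X\times A$. Both stacks are smooth, so Zariski's main theorem, applied over an atlas of $\NN$, shows that $j$ is an open immersion.

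Step (3), conclusion. By Step (1), the image of $j$ meets every $G$-orbit. As $G$ is irreducible, any two $k$-points of $\NN$ can be moved into this image by the same element of $G$. Therefore $\rho$ is injective on isomorphism classes, and the image of $j$ is all of $\rho^{-1}(U_X\times A(\Phi))$. So over each translate of $U_X\times A(\Phi)$, the morphism $\rho$ is proper and is a coarse moduli morphism. These translates cover $X(\Phi)$, and (a) follows.

(b): The coarse space has finite quotient singularities, so $A(\Phi)$ is $\Q$-factorial and $\Phi$ is simplicial. Each boundary divisor of $X(\Phi)$ is the image of a boundary divisor of the stack. By \re{mt}(b), a general point of the latter is a chain with one node, whose weight $\be$ we may take dominant. The valuation of the divisor is then a positive multiple of the order of $f(gx^\be y)$ along $x=0$ in $\A^1\times G\times X$. Write a general $g$ as $bu$, with $b\in B$ and $u$ in the opposite maximal unipotent subgroup. Then
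$$f_\chi(bux^\be y)=\chi(b)\,x^{\chi\cdot\be}f_\chi(x^{-\be}ux^\be y).$$
As $x^{-\be}ux^\be$ has a limit at $x=0$ and $y$ is general, the order is $\chi\cdot\be$. So the ray is spanned by $\pi(\be)$. Since $\pi(\La_\Q^+)$ is convex, it contains all of $\Phi$. \fp

Sakellaridis and Venkatesh call $X$ {\it wavefront\/} if $\mathcal V=\pi(\La_\Q^+)$. All symmetric spaces are wavefront, while $SO_{2n+1}/GL_n$ for $n\ge2$ is not \cite[\S2.1]{sv}. Together with \re{sph}, the following completes the proof of Theorem C.

\begin{stm}{Corollary}
Some toroidal compactification of $X$ is the coarse moduli space of a separated open substack of $\MM_X$ if and only if $X$ is wavefront. In that case all simplicial ones are. This applies to the wonderful compactification of any adjoint symmetric space.
\end{stm}

\pf. A toroidal compactification is one whose fan covers $\mathcal V$, so this is immediate from \re{sph}. For an adjoint symmetric space, $\mathcal V$ is a simplicial cone, and its faces form the fan of the wonderful compactification. \fp

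\begin{rmk}{Example}
Let $X=PGL_n/PO_n$, and let the $\be_i$ be the fundamental coweights. A reduction at $p_-$ is a smooth quadric in the fiber of a projective bundle. The group $P_\si$ singles out a partial flag in that fiber, and the chain is generic if the quadratic form is nondegenerate on each member of the flag. The coarse moduli space of these objects is the space of complete quadrics.
\end{rmk}

\section{Relationship with the group case}

The group is a homogeneous space in two ways, and both lead back to the stacks of Martens--Thaddeus.

First take $H=1$, so that $\MM_{\Y_H}(\Si)=\MM_G(\Si)$. This stack is irreducible and separated, and the $\Pi$-stable locus is a nonempty proper open substack. So every chain in it is $\Pi$-stable.

Next regard $G$ as the symmetric space $(G\times G)/G$, and lift a fan using cocharacters of the first factor only. The second bundle is then trivialized by its framing at $p_+$, so a reduction to the diagonal at $p_-$ is just a second framing of the first. Each parabolic $P_\si\times G$ acts transitively on $G$, so all chains are generic, and the stack $\NN$ of \re{sph} is again $\MM_G(\Si)$. This explains why, for the group, a condition on the splitting type alone is enough.

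\end{document}
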